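# Typical cocycles over hyperbolic systems have simple Lyapunov spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Viana conjectured that, over a hyperbolic measure with local product structure, an open and dense set of Hölder or smooth linear cocycles has simple Lyapunov spectrum. This was known for fiber-bunched cocycles. We prove it with no bunching assumption, for the general linear, special linear and symplectic groups. One residual and prevalent set of cocycles works for all such measures at once. The proof also applies to derivatives. In particular, for $2\le r\le\infty$, a $C^r$-open and dense set of volume-preserving Anosov diffeomorphisms has simple spectrum.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $D\ge2$, and let $f$ be a $C^{1+\beta}$ diffeomorphism of $M$. Put
$$W^s(x)=\{y:\ \limsup_{n\to\infty}\tfrac1n\log\operatorname{dist}(f^nx,f^ny)<0\},$$
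and define $W^u(x)$ in the same way using $f^{-1}$. A linear cocycle over $f$ has *simple spectrum* for an ergodic measure if all its Oseledets spaces have dimension one over the field $\mathbb K\in\{\mathbb R,\mathbb C\}$.

### Previous results

Simplicity for independent random matrices goes back to Guivarc'h–Raugi and Gol'dsheid–Margulis. For deterministic hyperbolic systems, the best results I know are the following.

* Viana [V] proved that, over a non-atomic ergodic hyperbolic measure with local product structure, an open and dense set of Hölder or smooth $SL(d,\mathbb K)$ cocycles has *at least one* nonzero exponent. Bessa, Bochi, Cambrainha, Matheus, Varandas and Xu [B+] extended this to other semisimple groups. Viana conjectured [V, p. 648] that the conclusion can be strengthened to simple spectrum.
* Bonatti–Viana [BV] and Avila–Viana [AV1] proved typical simplicity for *fiber-bunched* cocycles over Markov systems. Fiber bunching means that the non-conformality of the cocycle is uniformly dominated by the hyperbolicity of the base.
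* Backes, Poletti, Varandas and Lima [BPVL] proved the conjecture for fiber-bunched cocycles over hyperbolic SRB measures. They asked for open sets of non-fiber-bunched cocycles with simple spectrum and no dominated splitting.
* For derivative cocycles in regularity above $C^1$, simplicity was obtained under bunching assumptions by Mitsutani [Mi], for Anosov flows, and by Marin–Obata–Poletti [MOP], for classes of partially hyperbolic maps.

Some regularity is necessary, since the analogous statement for continuous cocycles is false [Bo].

### New results

Call an $f$-invariant probability $\mu$ **admissible** if it is ergodic, non-atomic and hyperbolic, and has the following weak product structure. There are probability spaces $(Y_1,m_1)$, $(Y_2,m_2)$ and a measurable map $\iota:Y_1\times Y_2\to M$ such that
$$\iota_*(m_1\times m_2)\ll\mu,\qquad \iota(a,b')\in W^u(\iota(a,b)),\qquad \iota(a',b)\in W^s(\iota(a,b))$$
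for all $a,a',b,b'$.

Local product structure in the sense of [V] implies this condition: let $\iota$ parametrize one product box of positive measure. Non-atomic ergodic hyperbolic measures that are SRB measures, or equilibrium states of Hölder potentials, are admissible. For these one can take $\iota$ to be the symbolic coding restricted to a cylinder; see [BPVL] and [MOP, §4].

Call a cocycle **totally simple** if it has simple spectrum for every admissible measure.

Let $G$ be $GL(d,\mathbb K)$, $SL(d,\mathbb K)$ or, for even $d$, $Sp(d,\mathbb K)$, where $d\ge2$. Put $G_0=SL(d,\mathbb K)$ in the first case and $G_0=G$ otherwise. Let $\mathcal C$ be $C^\infty(M,G)$, or $C^{r,\gamma}(M,G)$ with $r\ge0$ an integer, $\gamma\in[0,1]$ and $r+\gamma>0$. A *family* in $\mathcal C$ is a continuous map $[0,1]^w\to\mathcal C$, with $w\ge0$, that is Lipschitz for the uniform norm.

**Theorem A.** *Let $f$ be any $C^{1+\beta}$ diffeomorphism of $M$.*

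1. *For each admissible $\mu$, the cocycles with simple spectrum for $\mu$ contain an open and dense subset of $\mathcal C$.*
2. *The totally simple cocycles contain a residual subset of $\mathcal C$.*
3. *There is a compactly supported probability on $C^\infty(M,G_0)$, with the constant identity map in its support, that has the following property. For every family $(A_t)$ in $\mathcal C$ and almost every $h$, all the cocycles $A_th$ are totally simple.*

Part 1 is the conjectured open and dense statement. Part 3 says that the exceptional set has infinite codimension, in the sense that typical families with any finite number of parameters avoid it. In [V], infinite codimension means local containment in finite unions of submanifolds of arbitrarily large codimension. I do not prove that stronger property.

Next let $r\in\{2,3,\dots,\infty\}$. Let $\mathcal D$ be $\mathrm{Diff}^r(M)$, or its subgroup preserving a given smooth volume or symplectic form.

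**Theorem B.**

1. *For a residual set of $f\in\mathcal D$, the derivative cocycle $Df$ is totally simple.*
2. *Among volume-preserving (or symplectic) $C^r$ Anosov diffeomorphisms, an open and dense set has simple spectrum for the volume.*
3. *Among transitive $C^r$ Anosov diffeomorphisms, an open and dense set has simple spectrum for both the SRB measure and the measure of maximal entropy.*

### The method

We start from the scheme Poletti [P] used to obtain positive exponents over partially hyperbolic maps, which builds on [L, BGV, V, AV2]. Coincidence of exponents forces holonomy loops to preserve a measure on projective space. This obstruction is closed, and one destroys it by changing the cocycle near one point of a loop.

We apply this scheme inside a single Oseledets space, where measurable holonomies exist without any bunching. Such holonomies, and their use with Ledrappier's theorem, are familiar in measure rigidity [EM; BEFR, Appendix B]. The difficulty is that Oseledets spaces need not survive a perturbation.

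The new step is to use many loops at once. An $(\ell+1)\times(\ell+1)$ grid of intersections of stable and unstable sets is determined by $2\ell+1$ of its points, but it carries $\ell^2$ loops. At an exponentially small resolution there are $e^{O(\ell n)}$ possible grids. Under a random perturbation, each satisfies all its loop relations with probability at most $e^{-c\ell^2n}$. So for large $\ell$ no grid survives. We only ever compare two perturbations that both carry an obstruction, and therefore never need Oseledets spaces to persist. The counting is in the spirit of the prevalence arguments of [SYC].

## 2. Notation and quoted results

We treat two cases together.

* **Cocycle case.** Here $f$ is fixed, $A\in\mathcal C$, $E_x=\mathbb K^d$ and $G_0(x)=G_0$. Put $\alpha=\min(1,r+\gamma)$, with $\alpha=1$ for $C^\infty$.
* **Derivative case.** Here $f\in\mathcal D$, $A=Df$, $\mathbb K=\mathbb R$ and $\alpha=1$. Embed $M$ in some $\mathbb R^d$ and put $E_x=T_xM$. In the symplectic case let $G_0=Sp(D,\mathbb R)$ and $G_0(x)=Sp(E_x)$. Otherwise let $G_0=SL(D,\mathbb R)$ and $G_0(x)=SL(E_x)$.

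We call $(f,A)$ a *system*. Let $\pi_x$ be the orthogonal projection onto $E_x$. Linear maps defined on $E_x$ are extended by zero on $E_x^\perp$ and regarded as $d\times d$ matrices.

For $k\in\mathbb Z$, let $A^k_x:E_x\to E_{f^kx}$ be the $k$-th iterate of the cocycle, and put
$$\bar A^k_x=A^{-k}_{f^kx},\qquad J^k(x,y)=\bar A^k_yA^k_x.$$
Thus $A_x^0=\pi_x=\bar A^k_xA^k_x$ and $A^{k+l}_x=A^k_{f^lx}A^l_x$.

We use the following standard results. In (Q1)–(Q3), $\mu$ is ergodic, non-atomic and hyperbolic, and the statements hold on an invariant set $X$ of full measure.

**(Q1) Oseledets' theorem** [BP]. The projections $P^\lambda_x$ of the Oseledets splitting $E_x=\bigoplus_\lambda E^\lambda_x$ satisfy, as $k\to\pm\infty$,
$$\|A^k_xP^\lambda_x\|=e^{\lambda k+o(|k|)},\qquad \|P^\lambda_x\bar A^k_x\|=e^{-\lambda k+o(|k|)}.$$

**(Q2) Lyapunov charts** [BP, Ch. 5]. Let $u$ be the unstable dimension of $\mu$. Let $\chi>0$ be smaller than the absolute values of all exponents of $Df$, and let $\epsilon>0$. For $z\in X$ there are bi-Lipschitz charts centered at the points $f^kz$, with values in the unit ball of $\mathbb R^{D-u}\times\mathbb R^u$ for the maximum of the two Euclidean norms. Their domains contain $B(f^kz,c(z)e^{-\epsilon|k|})$, where $c(z)>0$. In these charts, $f$ differs by an $\epsilon$-Lipschitz map from a block diagonal linear map that contracts the first factor and expands the second by at least $e^\chi$.

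**(Q3) Stable partitions** (the construction of [LS, §3]; see also [BP, Ch. 9]). There are $\tau>0$, a finite measurable function $c$ and a measurable partition $\xi$ of $X$ such that:

* $f\xi(x)\subset\xi(fx)$ and $\bigcap_{n\ge0}f^n\xi(f^{-n}x)=\{x\}$;
* $\operatorname{diam}f^n\xi(x)\le c(x)e^{-\tau n}$ for $n\ge0$;
* if $y\in X\cap W^s(x)$, then $f^ny\in\xi(f^nx)$ for all large $n$.

The same holds for $f^{-1}$, and we use one $\tau$ for both.

**(Q4) Ledrappier's theorem** [L; see also AV2]. Let $\hat f$ be an automorphism of a Lebesgue probability space. Let $\mathcal B$ be a $\sigma$-algebra with $\hat f^{-1}\mathcal B\subset\mathcal B$ whose iterates generate. Let $\hat A$ be a $\mathcal B$-measurable $GL(m,\mathbb R)$ cocycle with $\log\|\hat A^{\pm1}\|$ integrable and all exponents equal. Then every measurable invariant family of probabilities on $\mathbb P(\mathbb R^m)$ is $\mathcal B$-measurable modulo null sets.

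**(Q5) The Shannon–McMillan–Breiman and Ornstein–Weiss theorems** [Sh]. Let $\mathcal P$ be a finite partition of an ergodic system, and let $\mathcal P_n(z)$ be the atom of $\bigvee_{k<n}f^{-k}\mathcal P$ containing $z$. Almost surely, both
$$-\tfrac1n\log\mu(\mathcal P_n(z))\quad\text{and}\quad\tfrac1n\log\min\{k\ge1:f^kz\in\mathcal P_n(z)\}$$
converge to $h_\mu(f,\mathcal P)$.

**(Q6) Furstenberg's lemma** [Z, §3.2]. If a probability on $\mathbb P(V)$ has noncompact stabilizer in $PGL(V)$, then it is carried by the union of two proper projective subspaces.

## 3. Holonomies inside an Oseledets space

Fix a system, an admissible $\mu$ and an exponent $\lambda$. Write $P_x=P^\lambda_x$.

**Lemma 1.** *For $x,y\in X$ with $y\in W^s(x)$, the limit*
$$H^s_{xy}=\lim_{n\to\infty}P_yJ^n(x,y)P_x$$
*exists, with error at most $e^{-\alpha\tau n+o(n)}$. It is an isomorphism $E^\lambda_x\to E^\lambda_y$, and*
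$$H^s_{yz}H^s_{xy}=H^s_{xz},\qquad A^1_yH^s_{xy}=H^s_{fx,fy}A^1_x.$$
*The same holds on unstable sets for $H^u_{xy}=\lim_{n\to\infty} P_yJ^{-n}(x,y)P_x$.*

*Proof.* We have
$$J^{n+1}(x,y)-J^n(x,y)=\bar A^{n+1}_y\,(A^1_{f^nx}-A^1_{f^ny})\,A^n_x.\tag{1}$$
The middle factor is $O(e^{-\alpha\tau n})$ by (Q3). By (Q1), for any two exponents $a,b$, the block $P^b_yJ^n(x,y)P^a_x$ has norm at most $e^{(a-b)n+o(n)}$, and its increments have norm at most
$$e^{(a-b-\alpha\tau)n+o(n)}.\tag{2}$$
Taking $a=b=\lambda$ proves convergence at the stated rate. If $b>a$, the block tends to zero. Summing the tail of its increments then shows that the block itself is bounded by (2).

Since $\|\pi_{f^ny}-\pi_{f^nx}\|=O(e^{-\tau n})$,
$$P_zJ^n(x,z)P_x=\sum_b\big(P_zJ^n(y,z)P^b_y\big)\big(P^b_yJ^n(x,y)P_x\big)+o(1).$$
For $b\ne\lambda$, one of the two factors obeys the improved bound (2), so their product tends to zero. This proves the composition rule. Invertibility follows because $H^s_{xx}=P_x$. Equivariance follows directly from the limit formula. ∎

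We also need a quantitative bound. Put
$$K(x)=\sup_{k\ge0}e^{-\alpha\tau k/4}\max\big(e^{-\lambda k}\|A^k_xP_x\|,\ e^{\lambda k}\|P_x\bar A^k_x\|\big).$$
This is finite. The identities $A^k_{fx}P_{fx}=A^{k+1}_xP_x\bar A^1_x$ and $P_{fx}\bar A^k_{fx}=A^1_xP_x\bar A^{k+1}_x$ give $K(fx)\le CK(x)$. If $\operatorname{dist}(f^nx,f^ny)\le c_0e^{-\tau n}$ for all $n\ge0$, summing (1) gives
$$\|H^s_{xy}\|\le C(c_0)K(x)K(y).\tag{3}$$

**Lemma 2.** *There are probabilities $\nu_x$ on $\mathbb P(E^\lambda_x)$ and a set of full measure on which $(H^s_{xy})_*\nu_x=\nu_y$ whenever $y\in W^s(x)$, and $(H^u_{xy})_*\nu_x=\nu_y$ whenever $y\in W^u(x)$.*

*Proof.* Regard $E^\lambda_x$ as a real space, of dimension $m$. If $\mathbb K=\mathbb C$, we push the measures to complex projective space at the end. Since the fibers are compact, there is a measurable family with $(A^1_x)_*\nu_x=\nu_{fx}$. We show that every such family is invariant under $H^s$. The same argument for $f^{-1}$ then gives invariance under $H^u$.

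Choose measurably a point $x^*\in\xi(x)$ depending only on the atom, and isometries $e_x:\mathbb R^m\to E^\lambda_x$. Put $\Phi_x=H^s_{x^*x}e_{x^*}$. For large $c_0$, the set
$$Z=\{x:\ K(x^*)\le c_0,\ c(x^*)\le c_0\}$$
is a union of atoms and has positive measure. Its return time $R$ is constant on atoms. The return map $\hat f=f^R$ and the $\sigma$-algebra of $\xi$-saturated subsets of $Z$ satisfy the hypotheses of (Q4), by (Q3).

By Lemma 1, with $y=\hat fx$,
$$\hat A(x):=\Phi_y^{-1}A^R_x\Phi_x=e_{y^*}^{-1}\,H^s_{f^R(x^*),\,y^*}\,A^R_{x^*}\,e_{x^*}.$$
This is constant on atoms. By (3) and $K(f^Rx^*)\le C^Rc_0$, we have $\|\hat A(x)^{\pm1}\|\le C^{R+1}$ for a suitable $C$. Kac's lemma gives the required integrability.

The condition number of $A^n_x|E^\lambda_x$ is subexponential. By recurrence, $\Phi^{\pm1}$ is bounded along a subsequence of almost every $\hat f$-orbit. Hence all exponents of $\hat A$ coincide.

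By (Q4), $(\Phi_x^{-1})_*\nu_x$ is constant on atoms outside a null subset of $Z$. This is the required invariance for pairs in a common atom. Discard the orbit of that null set and the points that visit $Z$ only finitely often. Any remaining pair in a common stable set eventually lies in a common atom in $Z$. Equivariance finishes the proof. ∎

**Lemma 3.** *Let $\dim_{\mathbb K}V\ge2$, and let $\Gamma\subset GL(V)$ be the stabilizer of a probability on $\mathbb P(V)$. There is a real polynomial $p$ on $\operatorname{End}(V)$ such that:*

* *$p$ vanishes on $\Gamma$;*
* *$p$ does not vanish identically on $g\Sigma$, whenever $g\in\Gamma$ and $\Sigma\subset SL(V)$ is a connected, unbounded, irreducible subgroup.*

*Proof.* Suppose first that $\Gamma$ is compact modulo scalars. Then it consists of similarities for some inner product. Using the Hilbert–Schmidt norm, take
$$p(g)=\Big\|g^*g-\frac{\operatorname{tr}g^*g}{\dim V}\,I\Big\|^2.$$
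If $p$ vanished on $g\Sigma$, then $\Sigma$ would consist of similarities of determinant one, and so would be bounded.

Otherwise, by (Q6), some proper subspace has positive measure. Consider those of least dimension. They meet pairwise in null sets, so finitely many of them, $W_1,\dots,W_k$, attain the largest measure. The group $\Gamma$ permutes these. Take
$$p(g)=\prod_{i=1}^k\|\operatorname{pr}_{W_i^\perp}\circ\, g|_{W_1}\|^2.$$
If $p$ vanished on $g\Sigma$, the orbit $\Sigma W_1$ would be finite. By connectedness $\Sigma$ would fix $W_1$, contrary to irreducibility. ∎

## 4. A closed obstruction to simplicity

An **$(s,\sigma,L)$-cut** at $z$ is a projection $P$ of $E_z$ such that, for all $k\ge0$,
$$\begin{aligned}
\|A^k_z(\pi_z-P)\|,\ \ \|(\pi_z-P)\bar A^{-k}_z\|&\le Le^{(s-\sigma)k},\\
\|A^{-k}_zP\|,\ \ \|P\bar A^k_z\|&\le Le^{-(s+\sigma)k}.
\end{aligned}$$
We allow $P=0$ and $P=\pi_z$. Also put
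$$\mathcal W^\pm_n(z)=\{y:\ \operatorname{dist}(f^{\pm k}y,f^{\pm k}z)<L^{-1}e^{-\sigma k}\text{ for }0\le k\le n\}.$$

A **type** is a tuple $\theta=(\Lambda,\sigma,s_1,s_2,u,q)$. Here $\Lambda\ge3$, $0\le u\le D$ and $q\ge1$ are integers, and $\sigma\in(0,1)$, $s_1$, $s_2$ are rational. There are countably many types.

**Definition.** Let $\ell,L$ be positive integers. A **$(\theta,\ell,L)$-obstruction** for $(f,A)$ consists of

* points $z_{ij}$ and matrices $P^1_{ij},P^2_{ij}$, for $0\le i,j\le\ell$, and
* a real polynomial $p$ on $d\times d$ matrices, of degree at most $q$, with coefficients in $[-1,1]$,

satisfying (O0)–(O6) below. We write $P_{ij}=P^2_{ij}-P^1_{ij}$ and, for $i,j\ge1$,
$$U^n_{ij}=P_{00}\,J^{-n}(z_{0j},z_{00})\,P_{0j}\,J^n(z_{ij},z_{0j}),$$
$$V^n_{ij}=J^{-n}(z_{i0},z_{ij})\,P_{i0}\,J^n(z_{00},z_{i0})\,P_{00}.$$

**(O0)** The maps $f^{\pm1}$ are $\Lambda$-Lipschitz. The maps $x\mapsto A_x^{\pm1}$ have supremum norm and $\alpha$-Hölder constant at most $\Lambda$.

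**(O1)** For $k\ge0$, both $\operatorname{dist}(f^kz_{ij},f^kz_{0j})$ and $\operatorname{dist}(f^{-k}z_{ij},f^{-k}z_{i0})$ are at most $Le^{-2\sigma k}$.

**(O2)** For $k\in\mathbb Z$, we have $\operatorname{dist}(f^kz_{ij},z_{i'j'})\ge L^{-1}e^{-|k|^{1/4}}$, unless $k=0$ and $(i,j)=(i',j')$.

**(O3)** Let $z=z_{ij}$, $n\ge0$ and $\eta=e^{-\sigma n}$. A set with pairwise distances greater than $\eta$ has at most $L\eta^{-(D-u)}$ points in $\mathcal W^+_n(z)$, and at most $L\eta^{-u}$ points in $\mathcal W^-_n(z)$. Every point of $\mathcal W^+_n(z)\cap\mathcal W^-_n(z)$ is at distance at most $L\eta$ from $z$.

**(O4)** For $b=1,2$, the matrix $P^b_{ij}$ is an $(s_b,\sigma,L)$-cut at $z_{ij}$.

**(O5)** For $i,j,n\ge1$, we have $|p(U^n_{ij}P_{ij}V^n_{ij})|\le Le^{-\sigma n}$.

**(O6)** For $i,j\ge1$ there is $B_{ij}\in G_0(z_{ij})$, commuting with $P^1_{ij}$ and $P^2_{ij}$, such that $\|B_{ij}^{\pm1}\|\le L$ and
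$$|p(U^n_{ij}B_{ij}P_{ij}V^n_{ij})|\ge1/L\quad\text{for all }n\ge L.$$

The product in (O5) approximates the holonomy around the loop $z_{00}\to z_{i0}\to z_{ij}\to z_{0j}\to z_{00}$. So (O5) is a relation satisfied by each loop, and (O6) says that inserting a matrix at $z_{ij}$ can break it.

Let $\mathcal O(\theta,\ell,L)$ be the set of systems, in $\mathcal C$ or in $\mathcal D$, that have such an obstruction.

**Lemma 4.** *The set $\mathcal O(\theta,\ell,L)$ is closed.*

*Proof.* All the data, including the $B_{ij}$, range in compact sets. Each condition is closed jointly in the system and the data. For (O3), note that $\mathcal W^\pm_n$ is defined by strict inequalities, so any violation persists under small changes. ∎

To construct obstructions we first need a grid with slow recurrence.

**Lemma 5.** *Let $\mu$ be admissible. Take independent samples $a_0,a_1,\dots$ of $m_1$ and $b_0,b_1,\dots$ of $m_2$, and put $z_{ij}=\iota(a_i,b_j)$. Almost surely, for each $\ell$, condition (O2) holds for all large $L$.*

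*Proof.* Each $z_{ij}$ has law absolutely continuous with respect to $\mu$. Two points in different rows and different columns have joint law absolutely continuous with respect to $\mu\times\mu$.

*The orbits are distinct.* Every stable or unstable set is $\mu$-null. Otherwise Egorov's theorem would give sets of fixed positive measure and arbitrarily small diameter, and $\mu$ would have an atom.

If $f^kz_{ij}=z_{i'j'}$ with $i\ne i'$, then $z_{i'1}\in W^u(f^kz_{i0})$, which has probability zero. The case $j\ne j'$ is symmetric. Periodic points also form a null set. So almost surely all the distances in (O2) are positive, and it remains to treat large $|k|$.

*The entropy is positive.* In a system of zero entropy, every $\sigma$-algebra $\mathcal B$ with $f^{-1}\mathcal B\subset\mathcal B$ is invariant modulo null sets. The partition $\xi$ would then be the partition into points. By (Q3), some set of full measure would meet each stable set at most once. This is impossible, because almost surely $z_{00}$ and $z_{10}$ are distinct points of that set in one stable set.

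*Polynomial bounds.* Choose a partition $\mathcal P$ with $h=h_\mu(f,\mathcal P)>0$, generated by finitely many small balls $B(x_l,t_l)$. By Fubini's theorem we can choose the radii so that
$$\sum_k\mu\{y:|\operatorname{dist}(x_l,y)-t_l|\le e^{-k}\}<\infty.$$
By Borel–Cantelli and the Lipschitz property of $f$, there is $C$ such that $B(z,e^{-Cn})\subset\mathcal P_n(z)$ for almost every $z$ and all large $n$. Apply (Q5) with $n=\lceil4h^{-1}\log |k|\rceil$, and repeat the argument for $f^{-1}$. We obtain $C'$ such that, for almost every $z$ and all large $|k|$,
$$\operatorname{dist}(f^kz,z)\ge|k|^{-C'},\qquad\mu\big(B(z,|k|^{-C'})\big)\le k^{-2}.$$

The first inequality handles $(i,j)=(i',j')$. The second, with Borel–Cantelli, gives $\operatorname{dist}(f^kz_{ij},z_{i'j'})\ge|k|^{-C'}$ for large $|k|$ when $i\ne i'$ and $j\ne j'$.

Suppose $j=j'$ and $i\ne i'$. As $k\to+\infty$, the point $f^kz_{ij}$ is exponentially close to $f^kz_{i'j}$. As $k\to-\infty$, it is exponentially close to $f^kz_{i,j+1}$. The two cases already treated therefore give a polynomial lower bound here too. The case $i=i'$, $j\ne j'$ is symmetric. ∎

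**Proposition 6.** *If $(f,A)$ is not totally simple, there is a type $\theta$ such that, for every $\ell$, the system belongs to $\mathcal O(\theta,\ell,L)$ for some $L$.*

*Proof.* Take an admissible $\mu$ and an exponent $\lambda$ with $\dim E^\lambda\ge2$. Fix one infinite grid $(z_{ij})$ satisfying Lemma 5 and contained in all the sets of full measure above.

Apply Lemma 3 to $\nu_{z_{00}}$, and let $\Gamma$ be its stabilizer. Extend the resulting polynomial to all matrices by $W\mapsto p(P^\lambda_{z_{00}}W|E^\lambda_{z_{00}})$, and rescale it so that its coefficients lie in $[-1,1]$. This fixes $q$.

Choose rational numbers $s_1>\lambda>s_2$ such that $\lambda$ is the only exponent in $[s_2,s_1]$. Let $P^b_{ij}$ be the sum of the Oseledets projections at $z_{ij}$ with exponent greater than $s_b$. Then $P_{ij}=P^\lambda_{z_{ij}}$.

Choose a positive rational $\sigma$ smaller than $1$, $\chi$, $\alpha\tau/2$ and the distance from $\{s_1,s_2\}$ to the set of exponents. Choose $\Lambda$ satisfying (O0), and let $u$ be the unstable dimension. The type is now fixed, independently of $\ell$.

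Fix $\ell$. We check that each condition holds for all large $L$. Conditions (O1), (O2) and (O4) follow from (Q3), Lemma 5 and (Q1), respectively.

For (O3), use (Q2) with $\epsilon<\sigma$ so small that $e^\chi-\epsilon\ge e^\sigma$ and $e^{-\chi}+\epsilon\le e^{-\sigma}$. For large $L$, the orbit segments defining $\mathcal W^\pm_n(z)$ stay in the charts. Let $v=(v^s,v^u)$ be the difference of two points in the chart at time zero.

The cone $|v^u|\ge|v^s|$ is forward invariant, and differences in it expand by at least $e^\sigma$. So for two points of $\mathcal W^+_n(z)$, either $|v^u|<|v^s|$ or $|v|\le2e^{-\sigma n}$. Likewise, for two points of $\mathcal W^-_n(z)$, either $|v^u|\ge|v^s|$ or $|v|\le2e^{-\sigma n}$. These alternatives give the assertion about the intersection. Dividing the stable, respectively unstable, coordinate into cubes of side $e^{-\sigma n}$ gives the two counting bounds.

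For (O5) and (O6), put
$$\mathsf a=H^u_{z_{0j}z_{00}}H^s_{z_{ij}z_{0j}},\qquad \mathsf b=H^u_{z_{i0}z_{ij}}H^s_{z_{00}z_{i0}}.$$
If $B$ commutes with $P_{ij}$, Lemma 1 gives
$$U^n_{ij}BP_{ij}V^n_{ij}=\mathsf aB\mathsf b+O(e^{-\sigma n}).$$
By Lemma 2, $\mathsf{ab}\in\Gamma$. Hence $p(\mathsf{ab})=0$, which proves (O5).

Now consider the elements of $G_0(z_{ij})$ that preserve every Oseledets space. Their restrictions to $E^\lambda$ contain a connected, unbounded, irreducible subgroup $\Sigma$ of $SL(E^\lambda)$:

* If $G_0$ is special linear, take $\Sigma=SL(E^\lambda)$, acting trivially on the other spaces.
* If $G_0$ is symplectic, then $E^a$ and $E^b$ are symplectically orthogonal unless $a+b=0$. For $\lambda\ne0$, take $\Sigma=SL(E^\lambda)$, acting by the dual representation on $E^{-\lambda}$ and trivially elsewhere. For $\lambda=0$, take $\Sigma=Sp(E^0)$.

By Lemma 3, $p$ is not identically zero on $\mathsf a\Sigma\mathsf b=(\mathsf{ab})(\mathsf b^{-1}\Sigma\mathsf b)$. This proves (O6). ∎

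## 5. Two elementary estimates

For a projection $P$ of $E_z$ and $B\in GL(E_z)$, put
$$\Delta_P(B)=PBP+I-P,\qquad\Pi_P(B)=\Delta_P(B)^{-1}PB,$$
whenever the inverse exists. If $B$ commutes with $P$, then
$$\Pi_P(B)=P,\qquad\det\Delta_P(B)=\det(B|\operatorname{im}P).\tag{4}$$
The next lemma says that $\Pi_P(B)$ describes what happens to a cut when $B$ is inserted at time zero.

**Lemma 7.** *Let $(f,A)$ and $(f',A')$ satisfy (O0). Let $P$ and $P'$ be $(s,\sigma,L)$-cuts for these systems at $z$ and $z'$. Let $B\in GL(E_z)$ satisfy $\|B-\pi_z\|\le1/(2L^2)$. Suppose that, for some $T\ge1$,*
$$\|A'^{\,T}_{z'}-A^T_zB\|,\quad\|A'^{\,-T}_{z'}-A^{-T}_z\|,\quad\|\pi_{z'}-\pi_z\|\ \le\ \delta.$$
*Then $\|P'-\Pi_P(B)\|\le C(L)\,(e^{-2\sigma T}+\Lambda^T\delta)$.*

*Proof.* Put $R_1=(I-P)P'$ and $R_2=PB(I-P')$. Up to errors $O(\delta)$, we may replace $I$ by $\pi_z$ in $R_1$ and by $\pi_{z'}$ in $R_2$. Inserting $\pi_z=\bar A^{\mp T}_zA^{\mp T}_z$ then gives
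$$R_1=\big[(\pi_z-P)\bar A^{-T}_z\big]\big[A'^{\,-T}_{z'}P'\big]+O(\Lambda^T\delta),$$
$$R_2=\big[P\bar A^T_z\big]\big[A'^{\,T}_{z'}(\pi_{z'}-P')\big]+O(\Lambda^T\delta).$$
By the definition of a cut, each product of brackets has norm at most $L^2e^{-2\sigma T}$. Finally,
$$\Delta_P(B)P'-PB=R_1-PBR_1-R_2,$$
and $\|\Delta_P(B)-I\|=\|P(B-\pi_z)P\|\le\frac12$. ∎

Let $\mathfrak g$ be the Lie algebra of $G_0$, regarded as a real Euclidean space.

**Lemma 8.** *Fix $q'$ and a norm on the space of restrictions to $G_0$ of real polynomials of degree at most $q'$. There are $C,\kappa>0$ such that, for every nonzero $\varphi$ in this space and every $t>0$,*
$$\operatorname{Leb}\{Z\in\mathfrak g:\ \|Z\|\le1,\ |\varphi(e^Z)|\le t\|\varphi\|\}\le Ct^\kappa.$$

*Proof.* Assume $\|\varphi\|=1$. Since $G_0$ is connected, the analytic function $Z\mapsto\varphi(e^Z)$ is not identically zero. So at each $Z$ it has a nonzero directional derivative of some order $k\ge0$. That derivative stays bounded away from zero near the pair $(\varphi,Z)$. Finitely many such neighborhoods cover the compact set of pairs.

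If $k=0$, the sublevel set is locally empty for small $t$. If $k\ge1$, use Fubini's theorem and the standard one-variable estimate: when $|\psi^{(k)}|\ge c$ on an interval, the set $\{|\psi|\le t\}$ has measure at most $C_k(t/c)^{1/k}$. ∎

## 6. Random perturbations have no large obstructions

### The perturbation

Put
$$r_n=e^{-n^{1/3}},\qquad\rho_n=e^{-n^{1/2}}.$$
For each $n\ge n_0$, with $n_0$ large, choose a maximal $r_n$-separated set $\mathcal N_n\subset M$. It has $O(r_n^{-D})$ points. List the pairs $a=(n,c)$ with $c\in\mathcal N_n$ as $a_1,a_2,\dots$, in order of nondecreasing *level* $n$.

For each $a$, choose a smooth function $\phi_a$ equal to $1$ on $B(c,4r_n)$ and supported in $B(c,5r_n)$, with $\|\phi_a\|_{C^k}\le C_kr_n^{-k}$.

*Cocycle case.* Let $\omega_a=Z_a$ be uniformly distributed in the closed ball of radius $\rho_n$ in $\mathfrak g$. Put
$$h_a(x)=\exp(\phi_a(x)Z_a),\qquad h_\omega=h_{a_1}h_{a_2}\cdots.$$

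*Derivative case.* Let $\omega_a=(Z_a,v_a)$ be uniformly distributed in the product of the closed balls of radius $\rho_n$ in $\mathfrak g$ and in $\mathbb R^D$. Use a chart centered at $c$, translated from a fixed finite atlas in which the preserved form, if there is one, is standard.

The vector fields $x\mapsto Z_ax$ and $x\mapsto v_a$ have polynomial potentials that depend linearly on $\omega_a$. These are Hamiltonians in the symplectic case and $(D-2)$-forms otherwise. Multiply the potentials by $\phi_a$, and let $h_a$ be the composition of the two resulting time-one maps. It preserves the given form and is supported in $B(c,5r_n)$. On $B(c,3r_n)$ it is, in the chart,
$$x\mapsto e^{Z_a}x+v_a.$$
Put $h_\omega=h_{a_1}\circ h_{a_2}\circ\cdots$.

In both cases the $\omega_a$ are independent, with joint law $\mathbf P$. The $C^k$ distance from $h_a$ to the identity is $O_k(\rho_nr_n^{-k-1})$, which is summable over $a$ for every $k$. Hence the products converge in $C^\infty$, uniformly in $\omega$, and $\omega\mapsto h_\omega$ is continuous on a compact space.

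For large $n_0$, all the $h_\omega$ are $C^2$-close to the identity. In particular they are diffeomorphisms in the derivative case. Since $\omega=0$ gives the identity, every $C^\infty$ neighborhood of the identity has positive probability.

### The main estimate

**Proposition 9.** *For every type $\theta$ and every $w\ge0$ there is $\ell=\ell(\theta,w)$ such that the following holds for all $L$.*

* *In the cocycle case, for every family $(A^\circ_t)_{t\in[0,1]^w}$,*
$$\mathbf P\{\omega:\ A^\circ_th_\omega\in\mathcal O(\theta,\ell,L)\text{ for some }t\}=0.$$
* *In the derivative case, where $w=0$, for every $f\in\mathcal D$,*
$$\mathbf P\{\omega:\ f\circ h_\omega\in\mathcal O(\theta,\ell,L)\}=0.$$

*Proof.* Fix $\ell$, $L$ and the unperturbed system or family. We bound the probability using the coordinates of level $n$, and then let $n\to\infty$. Constants $C$ and the terms $O(\cdot)$, $o(\cdot)$ may depend on all the fixed data. The constants $K_1,K_2,c_1,\kappa$ will be independent of $\ell$ and $L$.

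Choose integers $K_2>K_1\ge1$ with
$$e^{-2\sigma K_1}\le\Lambda^{-(8q+1)},\qquad\Lambda^{4K_1}e^{-\alpha\sigma K_2}\le\Lambda^{-(8q+1)}.$$
Put
$$T=K_1n,\quad N=K_2n,\quad\eta=e^{-\sigma N},\quad\eta_0=\Lambda^{-3N},\quad\delta=\Lambda^{3T}\eta^\alpha,\quad\varepsilon=\Lambda^{-(8q+1)n}.$$
Then
$$e^{-2\sigma T}\le\varepsilon,\qquad\eta_0\le\eta\le\Lambda^T\delta\le\varepsilon,\qquad\Lambda^N\eta_0\le e^{-2\sigma N}.\tag{5}$$
We write $(g,A)$ and $(g',A')$ for perturbed systems. In the cocycle case $g=g'=f$.

**Step 1. Cells.** Call $z_{ij}$ a *border point* if $i=0$ or $j=0$, and an *inner point* otherwise. Cover $M$, the cube of coefficients of $p$, and $[0,1]^w$ by minimal numbers of closed sets of diameter at most $\eta_0$.

A *cell* specifies one such set for each border point, one for $p$, and one for $t$. For each inner point it also specifies $c_{ij}\in\mathcal N_n$, with the requirement $\operatorname{dist}(z_{ij},c_{ij})\le r_n$.

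Every obstruction belongs to a cell. There are $2\ell+1$ border points, and $r_n^{-D\ell^2}=e^{o(n)}$. So the number of cells is at most
$$e^{c_1\ell n+o(n)},\tag{6}$$
where $c_1$ is independent of $\ell$ and $L$. The set of $\omega$ admitting an obstruction in a given cell is closed, by the proof of Lemma 4.

Fix a cell that contains an obstruction. By (O2), for large $n$ the centers $c_{ij}$ are at least $1/(2L)$ apart. Call the $\ell^2$ coordinates $\omega_{ij}:=\omega_{(n,c_{ij})}$ *active*, and fix all the other coordinates.

A *solution* is a choice of active coordinates, of $t$, and of an obstruction in this cell for the resulting system. Let $\Omega_{ij}$ be the set of values of $\omega_{ij}$ that occur in solutions. We will prove
$$\mathbf P(\omega_{ij}\in\Omega_{ij})\le e^{-\kappa\sigma n+o(n)},\tag{7}$$
uniformly in the cell and in the fixed coordinates.

**Step 2. The active coordinates act only at time zero.** Let $Q$ be the union of the closed balls of radius $6r_n$ about the $c_{ij}$. Outside $Q$, the perturbed map and its one-step matrices do not depend on the active coordinates. In the derivative case this uses the order of composition: the factors of level at least $n$ act first, and together they move points by $o(r_n)$.

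For large $n$ we have $L^{-1}e^{-N^{1/4}}>7r_n$. So by (O2), in any solution, the iterates $g^kz_{ij}$ with $|k|\le N$ avoid $Q$, except for the inner points themselves at $k=0$.

On $B(c_{ij},2r_n)$ only one active coordinate matters. Write $S=e^{Z_{ij}}$. In the derivative case, on this ball,
$$g(x)=F_1\big(SF_2(x)+v_{ij}\big).\tag{8}$$
Here $F_1,F_2$ are local diffeomorphisms independent of the active coordinates. They and their inverses have uniform $C^2$ bounds, and they are symplectic in the symplectic case.

Thus in both cases we have, on this ball,
$$A^1_x=C_1(gx)\,S\,C_2(x).\tag{9}$$
The factors $C_1,C_2$ do not depend on the active coordinates. They are uniformly $\alpha$-Hölder, and they and their inverses are uniformly bounded.

In the cocycle case, changing $t$ within the cell changes $C_1$, the one-step matrices and their inverses by $O(\eta_0)$.

**Step 3. Locating an inner point.** Fix $i,j\ge1$. Fix one solution, with map $g$ and point $z=z_{ij}$. Denote any other solution by primes, and put $y'=g^{-1}g'z'$. We claim that, with respect to $g$,
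$$y'\in\mathcal W^+_N(z),\qquad z'\in\mathcal W^-_N(z).\tag{10}$$

By Step 2, $g^ky'=g'^kz'$ and $g^kz'_{0j}=g'^kz'_{0j}$ for $1\le k\le N$. Apply (O1) to both solutions and use $\operatorname{dist}(z_{0j},z'_{0j})\le\eta_0$. This gives
$$\operatorname{dist}(g^ky',g^kz)\le2Le^{-2\sigma k}+\Lambda^N\eta_0\le3Le^{-2\sigma k}.$$
The right side is less than $L^{-1}e^{-\sigma k}$ once $k$ exceeds a constant independent of $n$. For the remaining $k$, use $\operatorname{dist}(y',z)=O(r_n)$ and the Lipschitz bound for $g$. This proves the first inclusion. The second follows in the same way from $g^{-k}z'=g'^{-k}z'$ and the border point $z_{i0}$.

By (10) and (O3), we can divide the solutions into *classes* such that any two solutions in one class satisfy
$$\operatorname{dist}(z_{ij},z'_{ij})\le C\eta,\qquad\operatorname{dist}(gz_{ij},g'z'_{ij})\le C\eta.\tag{11}$$
In the cocycle case $y'=z'$, so one class suffices. In the derivative case, cover $\mathcal W^+_N(z)$ and $\mathcal W^-_N(z)$ by closed $\eta$-balls centered at maximal separated sets. This gives at most $L^2\eta^{-D}$ classes.

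**Step 4. Comparing two solutions in one class.** Fix a class and a reference solution in it, now written without primes. Put $z=z_{ij}$. For $S'\in G_0$ define
$$B(S')=C_2(z)^{-1}S^{-1}S'C_2(z).$$
This is a bijection from $G_0$ to $G_0(z)$, and it is linear in the entries of $S'$.

Take another solution in the class. Put $S'=e^{Z'_{ij}}$ and $B=B(S')$. Then $\|B-\pi_z\|=O(\rho_n)$. By (9) and (11),
$$A'^{\,1}_{z'}=A^1_zB+O(\eta^\alpha).$$
At the times $0<|k|\le T$, Step 2 and (11) show that the two orbits are $O(\Lambda^T\eta)$ apart. Their one-step matrices, and the inverses of these, therefore differ by $O(\Lambda^T\eta^\alpha)$. Telescoping gives, for $1\le k\le T$,
$$A'^{\,k}_{z'}=A^k_zB+O(\delta),\qquad A'^{\,-k}_{z'}=A^{-k}_z+O(\delta),\qquad\bar A'^{\,-k}_{z'}=\bar A^{-k}_z+O(\delta).$$
Similarly, at corresponding border points, all the matrices $A^{\pm k}$ and $\bar A^{\pm k}$ with $k\le T$ differ by $O(\delta)$.

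Apply Lemma 7 at $z$. Apply it also at the border points, with the identity in place of $B$. Write $\Pi(B)=\Pi_{P^2_{ij}}(B)-\Pi_{P^1_{ij}}(B)$. By (5),
$$P'_{ij}=\Pi(B)+O(\varepsilon),$$
and the projections at corresponding border points differ by $O(\varepsilon)$.

The product in (O5) has eight cocycle factors, each of norm $O(\Lambda^n)$, and its other factors are bounded. Hence
$$U'^{\,n}_{ij}P'_{ij}V'^{\,n}_{ij}=U^n_{ij}\,B\,\Pi(B)\,V^n_{ij}+O(\Lambda^{8n}\varepsilon),$$
and both products have norm $O(\Lambda^{8n})$. The polynomials $p,p'$ have degree at most $q$, and their coefficients differ by at most $\eta_0$. So (O5) for the primed solution implies
$$\big|p\big(U^n_{ij}\,B\,\Pi(B)\,V^n_{ij}\big)\big|\le Le^{-\sigma n}+C\Lambda^{8qn}\varepsilon\le Ce^{-\sigma n}.\tag{12}$$
Everything on the left, except $S'$, is determined by the reference solution.

**Step 5. Inequality (12) is unlikely.** With $B=B(S')$, define
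$$\varphi(S')=\big|\det\Delta_{P^1_{ij}}(B)\,\det\Delta_{P^2_{ij}}(B)\big|^{2q}\;p\big(U^n_{ij}\,B\,\Pi(B)\,V^n_{ij}\big).$$
By Cramer's rule, this extends to a real polynomial in $S'$, whose degree is bounded in terms of $q$ and $d$ only. Let $\kappa$ be the exponent given by Lemma 8 for that degree.

Take $B_{ij}$ from (O6) for the reference solution, and define $S_*$ by $B(S_*)=B_{ij}$. Then $S_*$ lies in a compact subset of $G_0$ independent of $n$. By (4) and (O6), for $n\ge L$,
$$|\varphi(S_*)|\ge L^{-4qd-1}.$$
Thus $\|\varphi\|\ge1/C$.

On the other hand, (12) shows that every solution in the class has $|\varphi(e^{Z'_{ij}})|\le Ce^{-\sigma n}$. By Lemma 8, this confines $Z'_{ij}$ to a set of probability at most
$$C\rho_n^{-\dim\mathfrak g}e^{-\kappa\sigma n}=e^{-\kappa\sigma n+o(n)}.$$
In the cocycle case there is only one class, so (7) follows.

In the derivative case, (8) and (11) also give
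$$v'_{ij}=F_1^{-1}(gz)-S'F_2(z)+O(\eta).$$
Given $Z'_{ij}$, this has probability at most $C(\eta/\rho_n)^D$. The factor $\eta^D$ compensates for the number $L^2\eta^{-D}$ of classes, and $\rho_n^{-D}=e^{o(n)}$. So (7) holds in this case too.

**Step 6. Conclusion.** The active coordinates of every solution lie in $\prod_{i,j\ge1}\Omega_{ij}$, and these coordinates are independent. By (7) and Fubini's theorem, the probability of an obstruction in a given cell is at most $e^{-\kappa\sigma\ell^2n+o(n)}$. By (6), the probability in the proposition is at most
$$\exp\big((c_1\ell-\kappa\sigma\ell^2)\,n+o(n)\big).$$
Choose $\ell>c_1/(\kappa\sigma)$. This choice does not depend on $L$ or on the unperturbed system. Letting $n\to\infty$ finishes the proof. ∎

## 7. Proofs of the theorems

**Theorem A(3).** Use the law of $h_\omega$. By Proposition 6, every system that is not totally simple lies in the countable union
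$$\bigcup_\theta\bigcup_L\mathcal O\big(\theta,\ell(\theta,w),L\big).\tag{13}$$
By Proposition 9, almost every perturbed family avoids this union.

**Theorems A(2) and B(1).** Take $w=0$. Each set in (13) is closed, by Lemma 4. It has empty interior, by Proposition 9 and because every neighborhood of the identity has positive probability. Both $\mathcal C$ and $\mathcal D$ are Baire spaces, so the complement of (13) is a dense $G_\delta$ set.

**Theorem A(1).** Fix an admissible $\mu$, and list the exponents with multiplicity as $\lambda_1\ge\dots\ge\lambda_d$. Each function
$$A\longmapsto\lambda_1+\dots+\lambda_k=\inf_n\frac1n\int\log\|\wedge^kA^n_x\|\,d\mu(x)\tag{14}$$
is upper semicontinuous, and hence continuous at every point of a residual set. By A(2), there is therefore a dense set of cocycles that have simple spectrum and at which all exponents are continuous. Each of them has a neighborhood consisting of cocycles with simple spectrum. The union of these neighborhoods is open and dense.

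**Theorem B(2) and B(3).** The Anosov diffeomorphisms in question form an open subset of $\mathcal D$. Let $\mu_f$ be the normalized volume, the SRB measure or the measure of maximal entropy, as appropriate. It is the unique equilibrium state of a Hölder potential, and it is admissible [Bw].

By structural stability and uniqueness of equilibrium states, $\mu_f$ depends continuously on $f$ in the weak-$*$ topology. So (14), with $A=Df$ and $\mu=\mu_f$, is upper semicontinuous in $f$. The preceding argument applies, with B(1) in place of A(2). For B(3), intersect the two resulting open and dense sets. ∎

**Remark (subshifts).** Theorem A also holds for Hölder cocycles over a two-sided subshift on a finite alphabet, with its standard metric. Omit hyperbolicity from the definition of admissibility, and use Lipschitz functions $\phi_a$, so that the perturbations in part 3 are Lipschitz. Take $\xi$ to be the partition into local stable sets, and let $D$ be any integer larger than the upper box dimension. In (O3), keep only the assertion about the intersection. It is immediate for a shift, and it is the only part of (O3) used in the cocycle case. The rest of the proof is unchanged.

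## References

[AV1] A. Avila, M. Viana, *Simplicity of Lyapunov spectra: a sufficient criterion*, Port. Math. 64 (2007).

[AV2] A. Avila, M. Viana, *Extremal Lyapunov exponents: an invariance principle and applications*, Invent. Math. 181 (2010).

[B+] M. Bessa, J. Bochi, M. Cambrainha, C. Matheus, P. Varandas, D. Xu, *Positivity of the top Lyapunov exponent for cocycles on semisimple Lie groups over hyperbolic bases*, arXiv:1611.10158.

[BEFR] A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, *Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method*, arXiv:2502.14042.

[BGV] C. Bonatti, X. Gómez-Mont, M. Viana, *Généricité d'exposants de Lyapunov non-nuls pour des produits déterministes de matrices*, Ann. Inst. H. Poincaré Anal. Non Linéaire 20 (2003).

[Bo] J. Bochi, *Genericity of zero Lyapunov exponents*, Ergodic Theory Dynam. Systems 22 (2002).

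[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

[BPVL] L. Backes, M. Poletti, P. Varandas, with an appendix by Y. Lima, *Simplicity of Lyapunov spectrum for linear cocycles over non-uniformly hyperbolic systems*, Ergodic Theory Dynam. Systems 40 (2020); arXiv:1612.05056.

[BV] C. Bonatti, M. Viana, *Lyapunov exponents with multiplicity 1 for deterministic products of matrices*, Ergodic Theory Dynam. Systems 24 (2004).

[Bw] R. Bowen, *Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms*, Lecture Notes in Math. 470, 1975.

[EM] A. Eskin, M. Mirzakhani, *Invariant and stationary measures for the SL(2,ℝ) action on moduli space*, Publ. Math. IHÉS 127 (2018).

[L] F. Ledrappier, *Positivity of the exponent for stationary sequences of matrices*, in Lyapunov Exponents (Bremen, 1984), Lecture Notes in Math. 1186, 1986.

[LS] F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Ergodic Theory Dynam. Systems 2 (1982).

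[Mi] D. Mitsutani, *Simplicity of the Lyapunov spectrum for classes of Anosov flows*, arXiv:2102.08448.

[MOP] K. Marin, D. Obata, M. Poletti, *Simple Lyapunov spectrum of partially hyperbolic diffeomorphisms*, arXiv:2507.12715.

[P] M. Poletti, *Stably positive Lyapunov exponents for symplectic linear cocycles over partially hyperbolic diffeomorphisms*, arXiv:1605.00044.

[Sh] P. Shields, *The Ergodic Theory of Discrete Sample Paths*, American Mathematical Society, 1996.

[SYC] T. Sauer, J. Yorke, M. Casdagli, *Embedology*, J. Stat. Phys. 65 (1991).

[V] M. Viana, *Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents*, Ann. of Math. 167 (2008), 643–680.

[Z] R. Zimmer, *Ergodic Theory and Semisimple Groups*, Birkhäuser, 1984.
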